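# Birth and disappearance of shocks in the relativistic porous medium equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the singularities that the relativistic porous medium equation creates inside the support of its solutions, in any space dimension. Every bounded solution is smooth on an open set and vanishes almost everywhere outside it, and $1/2$ is the critical Hölder exponent for smoothness. For an open set of smooth positive data, the gradient blows up at a single point, with the rate and the cubic-root profile of Burgers' equation. Every such blow-up immediately produces a shock, whose strength is of order $\sqrt{t-T}$, where $T$ is the blow-up time. On a positive background, all shocks disappear in finite time.

**MSC Classification [2020]** 35K65, 35B65, 35B44, 35L67

## 1 Introduction

Our subject is the *relativistic porous medium equation*

$$u_t=\operatorname{div}\left(\frac{u^m\nabla u}{\sqrt{u^2+|\nabla u|^2}}\right),\qquad m>1. \tag{1.1}$$

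It goes back to Rosenau [25]; the physical constants have been scaled out. Where $|\nabla u|\ll u$, it behaves like the porous medium equation. Where $|\nabla u|\gg u$, it behaves like the equation of *diffusion in transparent media*,

$$u_t=\operatorname{div}\left(u^m\frac{\nabla u}{|\nabla u|}\right), \tag{1.2}$$

whose monotone one-dimensional solutions solve $u_t\pm(u^m)_x=0$. The first regime smooths a profile and the second steepens it.

Entropy solutions of (1.1) were constructed in [2]. Their jump conditions were derived in [14] and their waiting times were studied in [19]; see [11] for a survey. Much less is known about the interior of the support. Discontinuities were shown to form for related one-dimensional equations in [7, 8], and were observed numerically for (1.1) in [4, 13]. The regularity results of [3, 13] concern $m=1$, and require either special data or one space dimension.

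Giacomelli, Moll and Petitta [20] single out the dynamics of shock formation for (1.1) as an open problem, and propose (1.2) as a model for it. They exhibit a one-dimensional solution of (1.2) in which an interior jump appears and later vanishes. Here we treat (1.1) itself, in every dimension, and answer three questions.

*Where is a solution smooth?* In Section 3 we prove that a positive solution is smooth wherever its oscillation at a single small spatial scale $d$ is at most a small multiple of $\sqrt d$. A travelling wave shows that the exponent is sharp. As a consequence, every bounded solution is classical near almost every point at which it is positive (Theorem 3.1).

*How is a shock born?* In Section 4 we show that, for an open set of smooth data, the graph of the solution stays regular and becomes vertical at one point (Theorem 4.3). The blow-up rate is universal:

$$(T-t)\,\|\nabla u^{m-1}(t)\|_\infty\to 1/m .$$

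For a parabolic equation, a vertical tangent need not lead to a discontinuity: the travelling wave just mentioned keeps one forever. In Section 5 we prove that every nondegenerate blow-up does lead to one. By time $T+\tau$ there are jumps of size comparable to $\sqrt\tau$, on a space-time surface of area at least $c\,\tau^{(N+1)/2}$ (Theorem 5.1).

*Does it last?* In Section 6 we prove that on a positive background every bounded solution is smooth after a finite time (Theorem 6.1). Thus an open set of solutions passes from smooth to discontinuous and back.

Several tools are borrowed. The gradient estimate uses a two-point maximum principle, as in [21, 5]. Smoothing after a waiting time is known for the minimal surface flow [18]. Describing blow-up as the degeneration of a regular change of variables is classical for hyperbolic equations [15]. Stable blow-up with Burgers-type profiles was found for other equations in [9, 16], and our degenerate energy estimate is of Oleinik's type [24]. Inequalities generated by symmetries come from [6, 10], and the mollification argument in Section 5 follows [17].

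The main new difficulty is to pass beyond time $T$. Entropy could then be dissipated by fine corrugations of the level sets instead of by a jump. We exclude this by comparing the solution with its images under rigid motions adapted to the curvature of the critical level set.

We do not classify all possible first singularities, and we do not study the regularity of the shock surface.

## 2 Preliminaries and notation

Throughout, $N\ge1$, $k:=m-1>0$, $Q:=(0,\infty)\times\mathbb R^N$, and

$$Q_r(t_0,x_0):=(t_0-r,t_0+r)\times B_r(x_0).$$

We write $x=(y,x_N)$; the variable $y$ is absent if $N=1$. Standard mollifiers are denoted by $\rho_r$. For $BV$ functions we follow [1]. The set $J_u$ is the jump set of $u$ in $(t,x)$, and $[u]>0$ is the size of the jump. For a function $\ell$, let $J_\ell$ and $\Phi_\ell$ be primitives of $\ell(s)$ and $\ell'(s)s^m$.

Put

$$\mathbf w(s,\xi):=\frac{\xi}{\sqrt{s^2+|\xi|^2}},\qquad \mathbf a(s,\xi):=s^m\,\mathbf w(s,\xi).$$

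The field $\mathbf a$ is monotone in $\xi$, and $|\partial_s\mathbf a|\le(m+1)s^k$. Since $|\xi|\le s(1-|\mathbf w|)^{-1/2}$,

$$\mathbf a(s,\xi)\cdot\xi\ge s^m|\xi|-s^{m+1}\sqrt{1-|\mathbf w(s,\xi)|}. \tag{2.1}$$

### 2.1 The viscous equation

Given $0\le u_0\in L^\infty(\mathbb R^N)$ and $\varepsilon\in(0,1)$, let $u^\varepsilon$ solve

$$u_t=\operatorname{div}\mathbf z^\varepsilon,\qquad \mathbf z^\varepsilon:=\mathbf a(u,\nabla u)+\varepsilon u^k\nabla u, \tag{2.2}$$

with datum $\max\{u_0,\varepsilon\}*\rho_\varepsilon$. By [23, Chapter V], $u^\varepsilon$ is smooth, with bounded derivatives on bounded time intervals. It satisfies $\varepsilon\le u^\varepsilon\le\max\{\|u_0\|_\infty,\varepsilon\}$, and the comparison and $L^1$-contraction principles hold.

For every $\varepsilon\ge0$, equation (2.2) is invariant under rigid motions, time translations, and the scaling

$$u\mapsto\alpha\,u(t_0+\alpha^k(t-t_0),x),\qquad\alpha>0. \tag{2.3}$$

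**Lemma 2.1.** *Let $\varepsilon\ge0$. Let $u$ be a smooth solution of (2.2) on $[t_0,t_1]\times\mathbb R^N$, bounded with all its derivatives and with positive infimum. Consider the functions $u_t$, $u+k(t-t_0)u_t$ and $Yu$, where $Y$ is any infinitesimal rigid motion. If a linear combination of them with constant coefficients is nonnegative at $t_0$, it is nonnegative on $[t_0,t_1]$.*

*Proof.* By the invariances, these functions solve the linearized equation. That equation is uniformly parabolic with bounded coefficients, and the functions grow at most linearly. The maximum principle applies. ∎

In particular we have the Bénilan–Crandall inequality [6]

$$u_t^\varepsilon\ge-\frac{u^\varepsilon}{kt}. \tag{2.4}$$

Testing (2.2) with $u^\varepsilon$ times a cut-off bounds $\mathbf z^\varepsilon\cdot\nabla u^\varepsilon$ in $L^1_{loc}([0,\infty)\times\mathbb R^N)$. Hence $\varepsilon(u^\varepsilon)^k\nabla u^\varepsilon\to0$ in $L^2_{loc}$. By (2.1) and (2.4), $(u^\varepsilon)^{m+1}$ is bounded in $BV_{loc}(Q)$.

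### 2.2 Solutions

**Definition 2.2.** A *solution* of (1.1) with datum $u_0$ is a limit of $u^\varepsilon$ in $L^1_{loc}(Q)$ along a sequence $\varepsilon\to0$.

Solutions exist by compactness, and all our results hold for each of them. Let $\mathbf w$ be a weak$^*$ limit point of $\mathbf w(u^\varepsilon,\nabla u^\varepsilon)$, and put $\mathbf z:=u^m\mathbf w$. Then $u^{m+1}\in BV_{loc}(Q)$, $|\mathbf w|\le1$ and $u_t=\operatorname{div}\mathbf z$. For smooth $\ell$, the entropy dissipation is

$$\mathfrak m_\ell:=\operatorname{div}(\ell(u)\mathbf z)-\partial_tJ_\ell(u)=\lim_{\varepsilon\to0}\ell'(u^\varepsilon)\,\mathbf z^\varepsilon\cdot\nabla u^\varepsilon\quad\text{in }\mathcal D'(Q). \tag{2.5}$$

For integrable data, Definition 2.2 agrees with the usual notion. We check this by Kuznetsov's method [22].

**Proposition 2.3.** *If $u_0\in L^1\cap L^\infty$, every solution coincides with the entropy solution of [2], as defined in [19, Definition 2.2].*

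*Proof.* Let $\tilde u$ be the entropy solution and $\tilde{\mathbf z}=\mathbf a(\tilde u,\nabla\tilde u)$. Its entropy inequality involves two truncations. Take one of them constant wherever the other is nonzero, superpose, and add a multiple of the equation. For smooth nondecreasing $\ell$, with $\ell'$ compactly supported in $(0,\infty)$, this gives

$$\partial_tJ_\ell(\tilde u)-\operatorname{div}(\ell(\tilde u)\tilde{\mathbf z})+\ell'(\tilde u)\tilde{\mathbf z}\cdot\nabla\tilde u+|D_x^s\Phi_\ell(\tilde u)|\le0 .$$

Fix $\xi\in\mathbb R^N$ and let $\Psi=\int^{\tilde u}\ell'(s)\mathbf a(s,\xi)\,ds$. By the chain rule and the bound $|\mathbf a|\le s^m$,

$$\operatorname{div}\Psi\le\ell'(\tilde u)\,\mathbf a(\tilde u,\xi)\cdot\nabla\tilde u+|D_x^s\Phi_\ell(\tilde u)|.$$

Monotonicity then yields

$$\partial_tJ_\ell(\tilde u)-\operatorname{div}(\ell(\tilde u)\tilde{\mathbf z}-\Psi)+\ell'(\tilde u)(\tilde{\mathbf z}-\mathbf a(\tilde u,\xi))\cdot\xi\le0 .$$

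Let $\beta$ be smooth, odd and nondecreasing, with $\beta=1$ on $[\gamma,\infty)$ and $\beta'\le2/\gamma$, where $\gamma<\varepsilon$. Put $v=u^\varepsilon(t',x')$ and choose $\ell=\beta(\cdot-v)$, $\xi=\nabla v$, with the integral defining $\Psi$ starting at $v$.

Test with $\psi(x)\rho_r(x-x')\rho_{r'}(t-t')$, where $0\le\psi\in C_c^\infty$. Integrate in $(t',x')$, use (2.2), and let $r'\to0$. After an integration by parts in $x'$, the terms containing $\beta'\tilde{\mathbf z}\cdot\nabla v$ cancel. With $B=\int_0\beta$ we obtain

$$\begin{aligned}\frac d{dt}\iint B(\tilde u-v)\psi\rho_r\le\iint\Big[&\beta'\,(\mathbf a(\tilde u,\nabla v)-\mathbf z^\varepsilon)\cdot\nabla v\,\psi\rho_r\\&+\psi(\Psi-\beta\mathbf z^\varepsilon)\cdot\nabla\rho_r+\rho_r(\Psi-\beta\tilde{\mathbf z})\cdot\nabla\psi\Big].\end{aligned}$$

The first term is at most $C|\nabla v|\psi\rho_r\chi_{\{0<|\tilde u-v|<\gamma\}}$. Letting $\gamma\to0$ therefore gives

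$$\frac d{dt}\iint|\tilde u-v|\psi\rho_r\le\iint\Big[\varepsilon v^k|\nabla v|\,\psi|\nabla\rho_r|+(\tilde u^m+v^m)\rho_r|\nabla\psi|\Big].$$

Now let $\varepsilon\to0$, $r\to0$ and $\psi\uparrow1$, in this order. The last term disappears because $\|u^\varepsilon(t)-\varepsilon\|_1\le\|u_0\|_1$. ∎

## 3 Interior regularity

This section is devoted to the following result.

**Theorem 3.1.** *Let $u$ be a solution of (1.1).*

*(i) For every $M\ge1$ there are $\gamma_0\in(0,1/2)$ and $C$, depending only on $m,N,M$, with the following property. Let $R\le\gamma_0$ and $Q_R\Subset Q$. Assume that $1/M\le u\le M$ in $Q_R$, and that almost everywhere in $Q_R$*

$$|u(t,x)-u(t,x')|\le\gamma_0R\quad\text{whenever }|x-x'|\le R^2 .$$

*Then $u\in C^\infty(Q_{R/2})$ and $|\nabla u|\le C/R$ there.*

*(ii) There is an open set $O\subset Q$ such that $u$ is positive and $C^\infty$ in $O$, and $u=0$ almost everywhere in $Q\setminus O$.*

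In particular, a solution that is locally bounded away from zero and uniformly $C^\alpha$ in space, with $\alpha>1/2$, is smooth.

### 3.1 From bounds in measure to pointwise bounds

**Lemma 3.2.** *Let $M\ge1$ and $0<\sigma\le1/(2M)$. There is $\nu>0$ such that the following holds for $0<\varepsilon\le r\le1$. Let $u$ be a smooth solution of (2.2) in $Q_{2r}$, with $0<u\le M$ and $u_t\ge-M$. Let $P$ be affine in $(t,x)$, with $2/M\le P\le M$ in $Q_{2r}$ and $|\nabla_{t,x}P|\le M$. Put $\zeta=\pm(u-P)$, with either sign. If*

$$|\{\zeta>\sigma r\}\cap Q_{2r}|\le\nu r^{N+1},$$

*then $\zeta\le2\sigma r$ in $Q_r$.*

*Proof.* We use De Giorgi's iteration. Put

$$s_j=(2-2^{-j})\sigma r,\qquad r_j=(1+2^{-j})r,\qquad E_j=\{\zeta>s_j\}\cap Q_{r_j}.$$

Let $\beta$ increase linearly from $0$ at $s_j$ to $1$ at $s_{j+1}$, and be constant elsewhere. Let $\eta$ be a standard cut-off between $Q_{r_{j+1}}$ and $Q_{r_j}$. Test (2.2) with $\pm\beta(\zeta)\eta$.

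Where $\beta'(\zeta)\ne0$ we have $u\ge1/M$, so (2.1) gives

$$\mathbf z^\varepsilon\cdot\nabla(u-P)\ge c|\nabla\zeta|-C.$$

After an integration by parts, the time derivative contributes at most $C2^j|E_j|/r$. So does the term $\beta\,\mathbf a\cdot\nabla\eta$. For the remaining term, note that

$$\beta(\zeta)u^k\nabla u=\nabla\int_P^u\beta(\pm(s-P))s^k\,ds+O(\chi_{\{\zeta>s_j\}}).$$

One more integration by parts bounds it by $C\varepsilon4^j|E_j|/r^2$. Hence

$$\iint\eta\,|\nabla\beta(\zeta)|\le C4^j|E_j|/r.$$

Since $u_t\ge-M$, we have $|\partial_t\beta(\zeta)|\le\pm\partial_t\beta(\zeta)+4M\beta'(\zeta)$. Thus the time derivative of $\beta(\zeta)$ satisfies the same bound. Sobolev's inequality in $\mathbb R^{N+1}$ gives

$$|E_{j+1}|^{N/(N+1)}\le C4^j|E_j|/r .$$

Therefore $|E_j|\to0$ if $\nu$ is small. ∎

Taking $P$ constant and $r$ small, we obtain the following consequence. Suppose that $0<c_1\le u\le c_2$ almost everywhere in an open subset of $Q$. Then, along the approximating sequence,

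$$c_1-o(1)\le u^\varepsilon\le c_2+o(1)\quad\text{uniformly on compact subsets of that set.} \tag{3.1}$$

### 3.2 The gradient estimate

We use the unknown $q=-u^{-k}/k$. In this variable the diffusion along steep level sets is, to leading order, independent of the level.

**Lemma 3.3.** *For every $M\ge1$ there is $K\ge16$ such that the following holds for $0<\delta\le1/K$ and $\varepsilon\in[0,1]$. Let $u$ be a smooth solution of (2.2) in $[t_0-2\delta,t_0]\times\overline B_{3K\delta}(x_0)$. Assume that in this set $1/M\le u\le M$ and*

$$|q(t,x)-q(t,x')|\le\delta\quad\text{whenever }|x-x'|\le K\delta^2 .$$

*Then $|\nabla q(t_0,x_0)|\le6/(K\delta)$.*

*Proof.* We split the argument into steps. The constants $c,C$ depend only on $m,N,M$.

• *Step 0. The equation and the barrier.* Put $f=u^{-k}=-kq$, $p=\nabla q$ and $W=\sqrt{f^2+|p|^2}$. Then

$$q_t=a:D^2q+b+\varepsilon\Big(\frac{\Delta q}f+(m+k)\frac{|p|^2}{f^2}\Big),$$

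where

$$a=\frac1W\Big(I-\frac{p\otimes p}{W^2}\Big),\qquad b=\frac{m|p|^2}{fW}+\frac{kf|p|^2}{W^3}.$$

The matrix $a$ has eigenvalue $f^2/W^3$ along $p$ and eigenvalue $1/W$ on $p^\perp$. Also $|\partial_pb|\le C$ and $|\partial_fb|\le C(1+|p|)$.

Translate so that $(t_0,x_0)=(\delta,0)$, and put $r=K\delta$, $d_0=K\delta^2$. For $|t|\le\delta$ and $0\le d\le d_0$ define

$$D=d+\frac{d_0}8\Big(\frac{t_+}\delta\Big)^{3/2},\qquad\omega(t,d)=4\delta\Big(\frac D{d_0}\Big)^{2/3}-t,\qquad\psi(x)=\delta\frac{|x|^4}{r^4}.$$

Primes will denote derivatives in $d$. We have $\omega\ge0$, $\omega_t\ge-1$ and $D\le9d_0/8$. Moreover,

$$\omega'\ge\frac2{K\delta},\qquad\omega''=-\frac{\omega'}{3D},\qquad D\omega'\le3\delta,\qquad\frac1{D\omega'^2}\ge\frac{K^2\delta\,\omega'}{19}. \tag{3.2}$$

For $|x|\le r$ we also have $|\nabla\psi|\le4/K$ and $|D^2\psi|\le6\omega'/K$.

Consider

$$Z=q(t,x)-q(t,x')-\omega(t,|x-x'|)-\psi(x),\qquad|x|\le r,\quad d=|x-x'|\le d_0 .$$

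By hypothesis, $Z\le0$ if $t=-\delta$, $|x|=r$, $d=0$ or $d=d_0$.

• *Step 1. A positive maximum.* Suppose that $Z$ has a positive maximum over $-\delta\le t\le t_1$, for some $t_1\le\delta$. At a maximum point put $e=(x-x')/d$ and $\Lambda=q(t,x)-q(t,x')$, so that $\psi(x)<\Lambda\le\delta$. We show that, for $K$ large, the following cannot hold:

$$\big(|\nabla\psi|^2+\Lambda^2\big)\frac Dd\le\frac{200}{K^2}. \tag{3.3}$$

Use the indices $1,2$ for values at $x,x'$. Then $p_1=\omega'e+\nabla\psi$ and $p_2=\omega'e$. For all vectors $\xi,\xi'$,

$$D^2q_1\,\xi\cdot\xi-D^2q_2\,\xi'\cdot\xi'\le\omega''\big((\xi-\xi')\cdot e\big)^2+\frac{\omega'}d\big|(\xi-\xi')^\perp\big|^2+|D^2\psi||\xi|^2, \tag{3.4}$$

where $\perp$ denotes the component orthogonal to $e$.

Choose a rotation $\mathcal O$ with $\mathcal Oe=p_1/|p_1|$ and $|\mathcal O-I|\le C|\nabla\psi|/\omega'$. Let $(e_i)$ be an orthonormal basis of $e^\perp$. Apply (3.4) to the pairs

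$$\big(f_1W_1^{-3/2}\mathcal Oe,\ -f_2W_2^{-3/2}e\big)\qquad\text{and}\qquad\big(W_1^{-1/2}\mathcal Oe_i,\ W_2^{-1/2}e_i\big),$$

and add. Both $W_1$ and $W_2$ are comparable to $\omega'$, and $|W_1-W_2|\le|\nabla\psi|+C\Lambda$. Hence

$$a_1:D^2q_1-a_2:D^2q_2\le-\frac c{D\omega'^2}+C\,\frac{|\nabla\psi|^2+\Lambda^2}{d\,\omega'^2}+C\frac{|D^2\psi|}{\omega'}.$$

Furthermore, $b_1-b_2\le C(\delta\omega'+|\nabla\psi|)$.

For the viscous terms apply (3.4) to $(f_1^{-1/2}e,-f_2^{-1/2}e)$ and $(f_1^{-1/2}e_i,f_2^{-1/2}e_i)$. Their total contribution is at most

$$\varepsilon\frac{\omega'}D\Big[-c+C\Big(\Lambda^2\frac Dd+D\frac{|D^2\psi|}{\omega'}+\delta D\omega'+D|\nabla\psi|\Big)\Big].$$

Under (3.3), this is nonpositive for $K$ large, because $\delta\le1/K$ and $D\le2/K$. By (3.2), for $K$ large,

$$-1\le\omega_t\le q_t(t,x)-q_t(t,x')\le-cK^2\delta\omega'+C\delta\omega'+C\le-cK+C.$$

This is impossible for $K$ large.

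• *Step 2. A Hölder bound.* For $t\le0$ we have $D=d$, so (3.3) holds. Hence $Z\le0$ for $t\le0$. Evaluate at $(t,x)=(0,0)$, and repeat the argument with other centres. We obtain

$$q(t,x)-q(t,x')\le4\delta(d/d_0)^{2/3}\qquad\text{for }0\le t\le\delta,\ |x|\le r,\ d\le d_0 .$$

• *Step 3. Conclusion.* Suppose that $Z$ has a positive maximum at some $t\in(0,\delta]$. Step 2 gives $\psi<\Lambda\le4\delta(d/d_0)^{2/3}$. Therefore

$$|\nabla\psi|^2=\frac{16}{K^2}\Big(\frac\psi\delta\Big)^{3/2}\le\frac{128}{K^2}\frac d{d_0},\qquad\Lambda^2\le16\delta^2\frac d{d_0}.$$

Thus (3.3) holds again, a contradiction. So $Z\le0$ at $t=\delta$. Since $\omega(\delta,0)=0$, we conclude that

$$|\nabla q(\delta,0)|\le\omega'(\delta,0)=\frac{16}{3K\delta}.\qquad∎$$

### 3.3 Proof of Theorem 3.1

*Proof of (i).* Fix $(t_1,x_1)\in\overline{Q_{3R/4}}$, and let $B=B_{R^2/2}(x_1)$. A smooth weighted average of $u(t)$ over $B$ is Lipschitz in $t$, since $\mathbf z$ is bounded. By hypothesis, $u$ therefore differs from a constant by at most $2\gamma_0R$ on $I\times B$, for some interval $I$ around $t_1$.

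Apply (3.1) and a finite covering. For $\gamma_0$ and then $\varepsilon$ small, we have in $Q_{3R/4}$

$$\frac1{2M}\le u^\varepsilon\le2M,\qquad|u^\varepsilon(t,x)-u^\varepsilon(t,x')|\le6\gamma_0R\quad\text{if }|x-x'|\le R^2/8 .$$

Let $K$ be the constant of Lemma 3.3 for $2M$, and put $\delta=R/(16K)$. If $6(2M)^m\gamma_0\le1/(16K)$, the lemma applies at every point of $Q_{R/2}$. It gives $|\nabla u^\varepsilon|\le C/R$ there.

Equation (2.2) is then uniformly parabolic, independently of $\varepsilon$. Interior Hölder estimates for the gradient and Schauder estimates [23] complete the proof. ∎

**Corollary 3.4.** *For every $M\ge1$ there are $\sigma,\nu,r_0>0$ with the following property. Let $r\le r_0$ and $Q_{2r}\Subset Q$. Assume that $u^\varepsilon\le M$ and $u_t^\varepsilon\ge-M$ in $Q_{2r}$, and let $P$ be as in Lemma 3.2. If*

$$|\{|u-P|>\sigma r/2\}\cap Q_{2r}|<\nu r^{N+1},$$

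*then $u$ is positive and smooth in $Q_{r/2}$.*

*Proof.* Take $\sigma=\gamma_0/(8M)$ and $r_0=\gamma_0/(2M)$, and let $\nu$ be given by Lemma 3.2. By convergence in measure, that lemma applies to $u^\varepsilon$ for small $\varepsilon$. Hence $|u-P|\le2\sigma r$ in $Q_r$. The spatial oscillation of $u$ at distance $r^2$ is then at most $4\sigma r+Mr^2\le\gamma_0r$, and part (i) applies. ∎

*Proof of (ii).* The function $u^{m+1}\in BV_{loc}(Q)$ is approximately differentiable almost everywhere [1, Theorem 3.83]. At almost every point where $u>0$, Corollary 3.4 therefore applies for small $r$, with $P$ the approximate Taylor polynomial of $u$. ∎

**Example 3.5.** The exponent $1/2$ is sharp. Look for a travelling wave $u=\mathcal U(x_N-mt)$, with $\mathcal U(0)=1$ and flux $-(m\,\mathcal U-k)e_N$. The line $ms-k$ is tangent to $s^m$ at $s=1$, so

$$1-|\mathbf w|^2\sim mk(\mathcal U-1)^2 .$$

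Integrating the resulting ordinary differential equation gives a continuous decreasing profile with

$$|\mathcal U(\xi)-1|\sim\big(2|\xi|/\sqrt{mk}\big)^{1/2}\quad\text{as }\xi\to0.$$

Near $\xi=0$, this wave is the uniform limit of the travelling waves of (2.2) with the same flux, and those increase in time. The proof of Theorem 3.1(i) uses only such a local approximation. Its smallness assumption therefore cannot be replaced by a bound in $C^{1/2}$. Waves with a vertical tangent were found in [12] for (1.1) with a reaction term.

## 4 The gradient catastrophe

In Sections 4 and 5, $u_0$ is positive and differs from a positive constant by a function in $C_c^\infty(\mathbb R^N)$.

By standard quasilinear theory [23], (1.1) has a classical solution on a maximal interval $[0,T)$. It stays between $\min u_0$ and $\max u_0$, and it differs from the constant by a function that is continuous in time with values in every Sobolev space $H^l$. If $T<\infty$, its gradient is unbounded as $t\to T$.

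For $T'<T$, comparison with $u\pm C\varepsilon e^{Ct}$ shows that $u^\varepsilon\to u$ uniformly on $[0,T']\times\mathbb R^N$. Thus every solution agrees with the classical one before time $T$.

The function $v=\log u$ satisfies

$$v_t=e^{kv}\Big(\mathcal H+\frac{m|\nabla v|^2}{\sqrt{1+|\nabla v|^2}}\Big),\qquad\mathcal H=\operatorname{div}\frac{\nabla v}{\sqrt{1+|\nabla v|^2}}. \tag{4.1}$$

Here $\mathcal H$ is the mean curvature of the graph of $v$. It remains meaningful when the graph becomes vertical.

### 4.1 The blow-up profile

**Definition 4.1.** The solution has a *nondegenerate catastrophe* at $(T,x_*)$ if $T<\infty$, $u$ extends continuously to $t=T$, and the following hold, with $u_*:=u(T,x_*)$.

(a) Outside any neighbourhood of $x_*$, the derivatives $u_t$ and $\nabla u$ are bounded up to time $T$.

(b) In suitable Euclidean coordinates centred at $x_*$, we have $x_N=\phi(t,y,u(t,x))$ near $(T,x_*)$. The function $\phi(t,y,s)$ is $C^5$ up to $t=T$, and $g:=-\phi_s>0$ for $t<T$.

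(c) At $(T,0,u_*)$ we have $\nabla_y\phi=0$ and $g=0$, and the Hessian of $g$ in $(y,s)$ is positive definite.

**Proposition 4.2.** *At a nondegenerate catastrophe, put $\sigma=s-u_*$. Then*

$$\begin{aligned}\phi={}&mu_*^k(t-T)+\tfrac12Ay\cdot y+mku_*^{k-1}(t-T)\sigma-\mathcal C(y,\sigma)\\&+O\big((\sqrt{T-t}+|y|+|\sigma|)^4\big),\end{aligned} \tag{4.2}$$

*where $A$ is symmetric, $\mathcal C$ is a homogeneous cubic polynomial, and $\partial_\sigma\mathcal C$ is positive definite. Moreover, near $(T,0,u_*)$,*

$$g\asymp(T-t)+|y|^2+\sigma^2 . \tag{4.3}$$

*Finally, $(T-t)\|\nabla u^k(t)\|_\infty\to1/m$ as $t\to T$, and $u(T,0,x_N)-u_*\sim-c\,x_N^{1/3}$ for some $c>0$.*

*Proof.* We have

$$\partial_Nu=-1/g,\qquad\nabla_yu=\nabla_y\phi/g,\qquad u_t=\phi_t/g. \tag{4.4}$$

Hence (4.1) becomes

$$\phi_t=ms^k\frac{1+|\nabla_y\phi|^2}{\sqrt{1+|\nabla_y\phi|^2+s^2g^2}}+s^mg\,\mathcal H,$$

where $\mathcal H$ is a smooth function of $s$ and of the first two derivatives of $\phi$ in $(y,s)$.

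At $(T,0,u_*)$, the quantities $g$, $\nabla_{y,s}g$ and $\nabla_y\phi$ vanish. At that point, therefore,

$$\phi_t=mu_*^k,\qquad\nabla_y\phi_t=0,\qquad\phi_{ts}=mku_*^{k-1}.$$

Taylor's formula gives (4.2), (4.3) and $\min g(t,\cdot)\sim mku_*^{k-1}(T-t)$. The remaining assertions follow from (4.4), (4.2) and condition (a). ∎

Formula (4.2) is the implicit cubic profile of Burgers' equation, carried by a curved front. Diffusion does not appear in its leading terms.

### 4.2 Stable formation

Let $l=N+20$. Call $h_0\in C_c^\infty(\mathbb R^N)$ *admissible* if $1+\partial_Nh_0>0$. An admissible function defines a datum $u_0$ through

$$u_0(X+h_0(X)e_N)=e^{h_0(X)}.$$

**Theorem 4.3.** *(i) For every $M$ there are $\gamma,C>0$ with the following property. If $h_0$ is admissible, $\|h_0\|_{H^l}\le M$ and $\mu_0:=\min(1+\partial_Nh_0)\le\gamma$, then $T\le C\mu_0$. The graph of $u$ remains of class $C^5$ up to time $T$.*

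*(ii) Let $h_*\in C_c^\infty$ be such that $1+\partial_Nh_*\ge0$ vanishes at exactly one point, with positive definite Hessian there. Then every admissible $h_0$ sufficiently close to $h_*$ in $H^l$ leads to a nondegenerate catastrophe.*

*In particular, nondegenerate catastrophes occur for a nonempty set of data that is open in $1+C_c^\infty$ for the $H^l$ topology.*

*Proof.* • *Step 1. A regular chart.* As long as $\sup\partial_Nv<1$, define $h$ by

$$v(t,X+h(t,X)e_N)=h(t,X),$$

and put $\mu=1+\partial_Nh>0$. Then

$$\nabla v=\nabla h/\mu,\qquad v_t=h_t/\mu,\qquad1-\partial_Nv=1/\mu. \tag{4.5}$$

In particular, the chart persists for $t<T$ while $\nabla h$ is bounded.

The graph of $v$ is parametrized by $X\mapsto(X+he_N,h)$. Its upward normal is $(-\nabla h,\mu)/\mathcal W$, where $\mathcal W=\sqrt{\mu^2+|\nabla h|^2}>0$. If $(G^{ij})$ is the inverse of the induced metric, then $\mathcal H=G^{ij}h_{ij}/\mathcal W$. Thus (4.1) reads

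$$h_t=\mu\,a^{ij}h_{ij}+b,\qquad a^{ij}=e^{kh}\frac{G^{ij}}{\mathcal W},\qquad b=me^{kh}\frac{|\nabla h|^2}{\mathcal W}. \tag{4.6}$$

The coefficients are smooth functions of $(h,\nabla h)$, and $(a^{ij})$ is positive definite, also where $\mu=0$.

• *Step 2. An estimate independent of $\min\mu$.* In this step, $c$ and $C$ depend only on a bound for $\|h\|_{H^l}$. For $|\alpha|=l$, the function $h_\alpha=\partial^\alpha h$ satisfies

$$\partial_th_\alpha=\mu a^{ij}\partial_{ij}h_\alpha+\sum_n\alpha_n\,\partial_n(\mu a^{ij})\,\partial_{ij}\partial^{\alpha-e_n}h+\mathbf b\cdot\nabla h_\alpha+R_\alpha .$$

Here $\mathbf b$ is a smooth function of $(h,\nabla h,D^2h)$. Each term of $R_\alpha$ contains derivatives of order at most $l$, and at most one of them has order above $l/2+2$. Sobolev's embedding gives $\|R_\alpha\|_2\le C$.

Since $\mu\ge0$ on $\mathbb R^N$, Taylor's formula gives $|\nabla\mu|^2\le2\|D^2\mu\|_\infty\,\mu$. Hence $|\nabla(\mu a^{ij})|\le C\sqrt\mu$. Multiply by $h_\alpha$, integrate the first and third terms by parts, and sum over $\alpha$:

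$$\frac d{dt}\sum_{|\alpha|=l}\|h_\alpha\|_2^2\le-c\int\mu|D^{l+1}h|^2+C\int\sqrt\mu\,|D^{l+1}h||D^lh|+C\le C.$$

Also $\|h_t\|_2\le C$. There is therefore $T_1=T_1(M)>0$ such that $\|h(t)\|_{H^l}\le C(M)$ for $t<\min\{T,T_1\}$.

• *Step 3. Blow-up.* Consider a spatial minimum of $\mu$ at which $\mu\le1/2$. There $\nabla\partial_Nh=0$ and $|\nabla h|\ge1/2$. Differentiating (4.6), we find

$$\mu_t=\mu\,\partial_N(a^{ij}h_{ij})-k(1-\mu)b\le C\mu-c .$$

If $\gamma$ is small, $\min\mu$ decreases at a rate of at least $c/2$. Since it is positive before time $T$, we get $T\le C\mu_0<T_1$.

By Step 2 and (4.6), $h$ extends to $[0,T]\times\mathbb R^N$ as a $C^5$ function. By (4.5), $\min\mu(T,\cdot)=0$. This proves (i).

• *Step 4. Nondegeneracy.* If $h_0$ is close to $h_*$, then $T$ is small. Hence $\mu(T,\cdot)$ is close to $1+\partial_Nh_*$ in $C^2$. It therefore vanishes at exactly one point, with positive definite Hessian.

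The map $X\mapsto X+h(T,X)e_N$ is a homeomorphism, so $u$ is continuous up to time $T$. Condition (a) follows from (4.5). Near the vertical point, take the horizontal normal to the graph as the new direction $e_N$. The implicit function theorem gives $\phi$, and $g$ is a positive $C^2$ multiple of $\mu$. This yields (b) and (c).

Finally, $h_*$ may be any suitably normalized test function whose derivative $\partial_Nh_*$ has a unique, nondegenerate global minimum. Then $(1-\gamma)h_*$ is admissible. The correspondence $h_0\mapsto u_0$ is a homeomorphism onto a relatively open set for the $H^l$ topology. ∎

## 5 The birth of the shock

The next result applies to every nondegenerate catastrophe. It requires no smallness of $A$ or $\mathcal C$.

**Theorem 5.1.** *Let $u$ be a solution with a nondegenerate catastrophe at $(T,x_*)$. There are $c,C,\tau_0>0$ such that, for $0<\tau\le\tau_0$:*

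*(i) $[u]\le C\sqrt\tau$ on $J_u\cap\{t<T+\tau\}$;*

*(ii) the set*

$$S_\tau=\big\{(t,x)\in J_u:\ T\le t<T+\tau,\ |x-x_*|\le C\sqrt\tau,\ [u]\ge c\sqrt\tau\big\}$$

*satisfies $\mathcal H^N(S_\tau)\ge c\,\tau^{(N+1)/2}$.*

*Proof.* The idea is to follow the volume occupied by a thin band of levels. Without jumps, this volume would decrease at a definite rate and become negative.

• *Step 0. Normalization.* By the invariances, we may take $T=0$, $x_*=0$ and $u_*=1$, and use the coordinates of Definition 4.1. Fix

$$L:=1+\frac1{mk}\max_{|y|\le1,\ |\sigma|\le1}\partial_\sigma\mathcal C(y,\sigma),$$

and write $\tau=L\lambda^2$. Below, $\lambda$ is small, and constants are independent of $\lambda$ and $\varepsilon$.

We restart (2.2) at time $-\lambda^2$ from the smooth function $u(-\lambda^2)$. The original approximations converge uniformly at that time. By comparison, the restarted solutions lie between two rescalings (2.3) of the original ones, with $\alpha\to1$. They therefore converge to the same limit $u$. From now on $u^\varepsilon$ denotes the restarted solutions, and $\mathbf w,\mathbf z,\mathfrak m_\ell$ are constructed from them.

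• *Step 1. Three inequalities from the symmetries.* For $i<N$, consider the infinitesimal rigid motions

$$Y_i=\partial_{y_i}+\sum_{j<N}A_{ij}\big(y_j\partial_N-x_N\partial_{y_j}\big).$$

We claim that at $t=-\lambda^2$, on all of $\mathbb R^N$,

$$\partial_Nu\le Cu,\qquad|Y_iu|\le Cu,\qquad|u_t+m\partial_Nu|\le-C\lambda\,\partial_Nu+\frac{C'}\lambda u. \tag{5.1}$$

Near the origin $\partial_Nu=-1/g<0$. By (4.2)–(4.4),

$$g\,Y_iu=\phi_{y_i}-(Ay)_i-\phi\,(A\nabla_y\phi)_i=O(g)$$

and

$$g\,(u_t+m\partial_Nu)=\phi_t-m=O(\sqrt g).$$

Since $g^{-1/2}\le\lambda/g+1/\lambda$, the claim holds near the origin.

Away from the origin, $u_t$ and $\nabla u$ are bounded by condition (a). So is $Y_iu$. Indeed, $Y_iu_0$ has compact support, so Lemma 2.1 with $\varepsilon=0$ bounds $|Y_iu|$ by $C(u+|u_t|)$. This proves (5.1).

For small $\varepsilon$, (5.1) also holds for $u^\varepsilon$ at $t=-\lambda^2$, after enlarging $C'$. By Lemma 2.1 it persists, with the undifferentiated $u$ replaced by

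$$V:=u^\varepsilon+k(t+\lambda^2)u^\varepsilon_t .$$

For $t\le L\lambda^2$ we have $V\le C+C\lambda^2|u_t^\varepsilon|$. The third inequality then gives $|u_t^\varepsilon|\le C(|\partial_Nu^\varepsilon|+1/\lambda)$, and hence $V\le C(1+\lambda^2|\partial_Nu^\varepsilon|)$. Substituting back, we obtain on $[-\lambda^2,L\lambda^2]\times\mathbb R^N$

$$\begin{gathered}\partial_Nu^\varepsilon\le C,\qquad|Y_iu^\varepsilon|\le C(1+\lambda^2|\partial_Nu^\varepsilon|),\\|u_t^\varepsilon+m\partial_Nu^\varepsilon|\le C_1(\lambda^{-1}-\lambda\,\partial_Nu^\varepsilon).\end{gathered} \tag{5.2}$$

Integrate the last inequality along lines of speed $m\pm C_1\lambda$ and let $\varepsilon\to0$. With $t'=t+\lambda^2$, this gives

$$\begin{aligned}u(t,x)&\le u\big(-\lambda^2,\,x-(m+C_1\lambda)t'e_N\big)+C_1t'/\lambda,\\u(t,x)&\ge u\big(-\lambda^2,\,x-(m-C_1\lambda)t'e_N\big)-C_1t'/\lambda.\end{aligned} \tag{5.3}$$

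By (4.3) and condition (a), $u(-\lambda^2)$ is $C^{1/3}$ in $x_N$, uniformly in $\lambda$. The two continuous bounds in (5.3) thus differ by at most $C\lambda$. This proves (i).

• *Step 2. Rescaling.* Introduce the variables

$$t=\lambda^2\hat t,\qquad y=\lambda\hat y,\qquad x_N=mt+\tfrac12Ay\cdot y+\lambda^3\xi,\qquad u=1+\lambda U_\lambda .$$

The space-time Jacobian is $\lambda^{N+4}$. By (4.2), $U_\lambda(-1,\cdot)$ converges locally uniformly to the function $U_0$ defined by

$$\xi=-mk\,U_0-\mathcal C(\hat y,U_0).$$

This function tends to $\mp\infty$ as $\xi\to\pm\infty$. By (5.3), there is $\Xi$ such that, in the box

$$\mathcal B=\{-1<\hat t<L,\ |\hat y|<1,\ |\xi|<\Xi+1\},$$

we have

$$|U_\lambda|\le C,\qquad U_\lambda\ge1\ \text{ for }\xi<-\Xi,\qquad U_\lambda\le-1\ \text{ for }\xi>\Xi. \tag{5.4}$$

We also write $\mathcal B$ for the corresponding set in the original variables. There $|y|\le\lambda$ and $|x_N|\le C\lambda^2$, so the second inequality in (5.2) gives

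$$|\nabla_yu^\varepsilon+Ay\,\partial_Nu^\varepsilon|\le C(1+\lambda^2|\partial_Nu^\varepsilon|). \tag{5.5}$$

By (5.2) and (5.5), the following inequalities between measures hold in $\mathcal B$:

$$D_\xi U_\lambda\le C\lambda^2,\qquad|D_{\hat t}U_\lambda|+|D_{\hat y}U_\lambda|\le C(1-D_\xi U_\lambda).$$

Together with (5.4), they bound $U_\lambda$ in $BV(\mathcal B)$. In the original variables,

$$|D_{t,x}u|(\mathcal B)\le C\lambda^{N+2},\qquad|D_yu+Ay\,D_Nu|(\mathcal B)\le C\lambda^{N+4}. \tag{5.6}$$

• *Step 3. The entropy dissipation.* Put

$$\mathcal S=\sqrt{1+|Ay|^2},\qquad n=(-Ay,1)/\mathcal S.$$

For a large fixed $C_2$, define the nonnegative measure

$$\mathcal E=\lambda^4(C_2-D_Nu)+\sqrt{1+w_N}\,\mathcal L^{N+1}+[u]^3\,\mathcal H^N\llcorner J_u ,$$

where $w_N=\mathbf w\cdot e_N$. We claim that, for every smooth $\ell$,

$$\big|\mathfrak m_\ell+n\cdot D_x\Phi_\ell(u)\big|\le C\|\ell'\|_\infty\,\mathcal E\quad\text{in }\mathcal B. \tag{5.7}$$

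By linearity it suffices to treat nondecreasing $\ell$.

For the lower bound, use (2.5), (2.1), the inequality $1-|\mathbf w|\le1+w_N$, and the concavity of the square root. For any smooth unit field $e$, they give

$$\mathfrak m_\ell\ge-e\cdot D_x\Phi_\ell(u)-C\|\ell'\|_\infty\sqrt{1+w_N}. \tag{5.8}$$

For the upper bound, we first estimate the tilt of the level sets. By (5.5), the component of $\nabla u^\varepsilon$ orthogonal to $n$ is at most $C(1+\lambda^2|\nabla u^\varepsilon|)$. When $|\nabla u^\varepsilon|$ exceeds a large constant, this bound and $\partial_Nu^\varepsilon\le C$ force $n\cdot\nabla u^\varepsilon<0$. Consequently, at every point of $\mathcal B$,

$$|\nabla u^\varepsilon|+n\cdot\nabla u^\varepsilon\le C\lambda^4|\nabla u^\varepsilon|+\frac C{1+|\nabla u^\varepsilon|}.$$

Here $|\nabla u^\varepsilon|\le C(C_2-\partial_Nu^\varepsilon)$, and the last term is at most $C\sqrt{1+w_N(u^\varepsilon,\nabla u^\varepsilon)}$. Lower semicontinuity and concavity give

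$$|D_xu|+n\cdot D_xu\le C\mathcal E. \tag{5.9}$$

Now let a subscript $\gamma$ denote mollification in $(t,x)$. Since $\partial_tu_\gamma=\operatorname{div}\mathbf z_\gamma$,

$$\mathfrak m_\ell=\lim_{\gamma\to0}\ell'(u_\gamma)\,\mathbf z_\gamma\cdot\nabla u_\gamma .$$

Put $V_\gamma=(u^2)_\gamma-(u_\gamma)^2$. As $u$ lies between two positive constants,

$$|\mathbf z_\gamma|\le(u^m)_\gamma\le(u_\gamma)^m+CV_\gamma .$$

It follows that

$$\ell'(u_\gamma)\mathbf z_\gamma\cdot\nabla u_\gamma+n\cdot\nabla\Phi_\ell(u_\gamma)\le C\|\ell'\|_\infty\big(|\nabla u_\gamma|+n\cdot\nabla u_\gamma+V_\gamma|\nabla u_\gamma|\big).$$

The first two terms in parentheses converge to the left-hand side of (5.9).

For the third, use $|\nabla u_\gamma|\le|D_xu|*\rho_\gamma$ and transfer the convolution to $V_\gamma$. At a point of approximate continuity, $V_\gamma*\rho_\gamma\to0$. At a jump point, its upper limit is at most $[u]^2$. These two kinds of points carry $|D_xu|$, by [1, Theorem 3.78 and Lemma 3.76]. By Fatou's lemma, every limit of $V_\gamma|\nabla u_\gamma|$ is at most $[u]^3\mathcal H^N\llcorner J_u$. This proves (5.7).

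• *Step 4. The flux saturates.* We show that

$$\iint_{\mathcal B}\sqrt{1+w_N}\,dx\,dt=o(\lambda^{N+4})\quad\text{as }\lambda\to0. \tag{5.10}$$

Along a subsequence of any sequence $\lambda\to0$, we have $U_\lambda\to\bar U$ in $L^1(\mathcal B)$, and the rescaled $w_N$ converge weakly$^*$ to some $\bar w$. For a vector field $\mathbf F=(F',F_N)$,

$$\lambda^3\partial_t=\lambda\partial_{\hat t}-m\partial_\xi,\qquad\lambda^3\operatorname{div}\mathbf F=\partial_\xi(F_N-Ay\cdot F')+\lambda^2\operatorname{div}_{\hat y}F'.$$

Multiplying $u_t=\operatorname{div}\mathbf z$ by $\lambda^3$ gives $\partial_\xi\bar w=0$ in the limit.

Next apply (5.8) with $e=e_N$ and $\ell(s)=(s-1)/\lambda$. Up to constants, $J_\ell(u)=\lambda U_\lambda^2/2$ and $\Phi_\ell(u)=U_\lambda+O(\lambda)$. Multiplying by $\lambda^3$ and passing to the limit gives

$$\partial_\xi\big(\bar U(1+\bar w)\big)\ge0 .$$

The factor $1+\bar w$ is nonnegative and independent of $\xi$. By (5.4) it must vanish. The nonnegative rescaled functions $1+w_N$ therefore tend to zero in $L^1$, which gives (5.10).

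• *Step 5. Conclusion.* Fix nonnegative functions $\theta\in C_c^\infty(-1,1)$ and $\eta\in C_c^\infty(\{|\hat y|<1\})$, both of integral one. If $N=1$, take $\eta=1$. Choose

$$\ell(s)=\lambda^{-1}\theta'\big((s-1)/\lambda\big).$$

Then $J_\ell(u)=\theta(U_\lambda)$ and $\|\ell'\|_\infty\le C\lambda^{-2}$. By (5.4), $J_\ell(u)$ and $\ell(u)$ vanish near the two $\xi$-faces of $\mathcal B$.

Test the identity $\partial_tJ_\ell(u)=\operatorname{div}(\ell(u)\mathbf z)-\mathfrak m_\ell$ with $\eta$ in $\mathcal B$. The tangential part of $\mathbf w$ has length at most $\sqrt{2(1+w_N)}$, so the flux term is bounded by $C\lambda^{-2}\mathcal E(\mathcal B)$. Discard the nonnegative term at the final time and use (5.7):

$$-\lambda^{N+2}\iint\theta(U_\lambda(-1))\,\eta\,d\xi\,d\hat y\le\int_{\mathcal B}\eta\,n\cdot D_x\Phi_\ell(u)+C\lambda^{-2}\mathcal E(\mathcal B). \tag{5.11}$$

By the definitions of $U_0$ and $L$, the double integral on the left tends to

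$$\iint\theta(\sigma)\,\eta(\hat y)\,\big(mk+\partial_\sigma\mathcal C(\hat y,\sigma)\big)\,d\sigma\,d\hat y\le mkL .$$

On the right, write

$$n\cdot\nabla=\mathcal S\,\partial_N-\mathcal S^{-1}Ay\cdot(\nabla_y+Ay\,\partial_N).$$

By (5.6), the second part contributes $O(\lambda^{N+3})$. The first part can be integrated in $x_N$. By (5.4), the result on each line is $-\mathcal S$ times

$$\int\ell'(s)s^m\,ds=\int\theta\Big(\frac{s-1}\lambda\Big)mk\,s^{m-2}\,ds=\lambda\big(mk+O(\lambda)\big).$$

Its total contribution is thus $-\lambda^{N+2}\big(mk(L+1)+O(\lambda)\big)$. Inequality (5.11) becomes

$$mk-o(1)\le C\lambda^{-N-4}\mathcal E(\mathcal B).$$

By (5.6) and (5.10), the first two parts of $\mathcal E(\mathcal B)$ are $o(\lambda^{N+4})$. Hence

$$\int_{J_u\cap\mathcal B}[u]^3\,d\mathcal H^N\ge c\lambda^{N+4}.$$

By (5.6), jumps smaller than $c_1\lambda$ contribute at most $Cc_1^2\lambda^{N+4}$ to this integral. Choose $c_1$ small and recall that $[u]\le C\lambda$. We obtain

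$$\mathcal H^N\big(J_u\cap\mathcal B\cap\{[u]\ge c_1\lambda\}\big)\ge c\lambda^{N+1}.$$

There are no jumps for $t<0$, and $\tau=L\lambda^2$. This proves (ii). ∎

## 6 Disappearance of shocks

**Theorem 6.1.** *Let $0\le u_0\in L^\infty(\mathbb R^N)$ and $\bar u>0$. Assume that either $u_0-\bar u\in L^1(\mathbb R^N)$, or $u_0$ is periodic with mean $\bar u$. Then, for every solution $u$, there is $T^*<\infty$ such that $u$ is positive and $C^\infty$ in $(T^*,\infty)\times\mathbb R^N$.*

*Proof.* Let $\Omega$ be $\mathbb R^N$ in the first case and a period cell in the second. Put $\Theta(p)=\sqrt{1+|p|^2}-1$. For bounded $s$,

$$\mathbf a(s,\xi)\cdot\xi\ge c\,\Theta\big((m+1)s^m\xi\big).$$

Test (2.2) with $u^\varepsilon-\bar u$. By lower semicontinuity of convex functionals of measures,

$$\int_0^\infty\!\!\int_\Omega\Theta(D_xu^{m+1})<\infty. \tag{6.1}$$

Suppose that the conclusion fails. Then there are points $(t_j,x_j)$, with $t_j\to\infty$, near which $u$ is not both positive and smooth. Put $u_j=u(t_j+\cdot,x_j+\cdot)$.

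By (6.1), $|D_xu_j^{m+1}|\to0$ on bounded sets. By (2.4), the functions $u_j^{m+1}$ are locally bounded in $BV$. A subsequence of $u_j$ thus converges in $L^1_{loc}$ to a function of time alone.

This limit equals $\bar u$. In the first case this follows from $\|u(t)-\bar u\|_1\le\|u_0-\bar u\|_1$, and in the second from conservation of mass. For large $j$, Corollary 3.4 applies at $(t_j,x_j)$, with $P=\bar u$ and a fixed radius. This is a contradiction. ∎

Combining Theorems 4.3, 5.1 and 6.1 gives the following.

**Corollary 6.2.** *For every $m>1$ and $N\ge1$ there is a nonempty set of positive data, open in $1+C_c^\infty$ for the $H^l$ topology, whose solutions behave as follows. They are smooth up to a time $T$, at which they develop a single cubic-root cusp. They have a jump set of positive $\mathcal H^N$-measure in every time interval $[T,T+\tau)$. They are smooth again after a finite time.*

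## References

[1] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford University Press, 2000.

[2] F. Andreu, V. Caselles, J. M. Mazón, The Cauchy problem for a strongly degenerate quasilinear equation, *J. Eur. Math. Soc.* 7 (2005), 361–393.

[3] F. Andreu, V. Caselles, J. M. Mazón, Some regularity results on the 'relativistic' heat equation, *J. Differential Equations* 245 (2008), 3639–3663.

[4] F. Andreu, V. Caselles, J. M. Mazón, J. Soler, M. Verbeni, Radially symmetric solutions of a tempered diffusion equation. A porous media, flux-limited case, *SIAM J. Math. Anal.* 44 (2012), 1019–1049.

[5] B. Andrews, J. Clutterbuck, Time-interior gradient estimates for quasilinear parabolic equations, *Indiana Univ. Math. J.* 58 (2009), 351–380.

[6] Ph. Bénilan, M. G. Crandall, Regularizing effects of homogeneous evolution equations, in *Contributions to Analysis and Geometry*, Johns Hopkins University Press, 1981, 23–39.

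[7] M. Bertsch, R. Dal Passo, Hyperbolic phenomena in a strongly degenerate parabolic equation, *Arch. Rational Mech. Anal.* 117 (1992), 349–387.

[8] Ph. Blanc, On the regularity of the solutions of some degenerate parabolic equations, *Comm. Partial Differential Equations* 18 (1993), 821–846.

[9] T. Buckmaster, S. Shkoller, V. Vicol, Formation of point shocks for 3D compressible Euler, *Comm. Pure Appl. Math.* 76 (2023), 2073–2191.

[10] L. A. Caffarelli, J. L. Vázquez, N. I. Wolanski, Lipschitz continuity of solutions and interfaces of the $N$-dimensional porous medium equation, *Indiana Univ. Math. J.* 36 (1987), 373–401.

[11] J. Calvo, J. Campos, V. Caselles, O. Sánchez, J. Soler, Flux-saturated porous media equations and applications, *EMS Surv. Math. Sci.* 2 (2015), 131–218.

[12] J. Calvo, J. Campos, V. Caselles, O. Sánchez, J. Soler, Pattern formation in a flux limited reaction–diffusion equation of porous media type, *Invent. Math.* 206 (2016), 57–108.

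[13] J. A. Carrillo, V. Caselles, S. Moll, On the relativistic heat equation in one space dimension, *Proc. London Math. Soc.* 107 (2013), 1395–1423.

[14] V. Caselles, On the entropy conditions for some flux limited diffusion equations, *J. Differential Equations* 250 (2011), 3311–3348.

[15] D. Christodoulou, *The Formation of Shocks in 3-Dimensional Fluids*, European Mathematical Society, 2007.

[16] C. Collot, T.-E. Ghoul, N. Masmoudi, Singularity formation for Burgers' equation with transverse viscosity, *Ann. Sci. Éc. Norm. Supér.* 55 (2022), 1047–1133.

[17] J. Duchon, R. Robert, Inertial energy dissipation for weak solutions of incompressible Euler and Navier–Stokes equations, *Nonlinearity* 13 (2000), 249–255.

[18] K. Ecker, Estimates for evolutionary surfaces of prescribed mean curvature, *Math. Z.* 180 (1982), 179–192.

[19] L. Giacomelli, S. Moll, F. Petitta, Optimal waiting time bounds for some flux-saturated diffusion equations, *Comm. Partial Differential Equations* 42 (2017), 556–578; arXiv:1607.01245.

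[20] L. Giacomelli, S. Moll, F. Petitta, Nonlinear diffusion in transparent media, arXiv:2102.02587.

[21] H. Ishii, P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, *J. Differential Equations* 83 (1990), 26–78.

[22] N. N. Kuznetsov, Accuracy of some approximate methods for computing the weak solutions of a first-order quasi-linear equation, *USSR Comput. Math. Math. Phys.* 16 (1976), no. 6, 105–119.

[23] O. A. Ladyženskaja, V. A. Solonnikov, N. N. Ural'ceva, *Linear and Quasi-linear Equations of Parabolic Type*, American Mathematical Society, 1968.

[24] O. A. Oleinik, E. V. Radkevich, *Second Order Equations with Nonnegative Characteristic Form*, Plenum Press, 1973.

[25] P. Rosenau, Tempered diffusion: a transport process with propagating fronts and inertial delay, *Phys. Rev. A* 46 (1992), R7371–R7374.
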